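\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\Sym}{\operatorname{Sym}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lo}{\underline{\Phi}}
\newcommand{\up}{\overline{\Phi}}
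\newcommand{\step}[2]{\medskip\noindent\textit{Step #1. #2}}

\title{Regularity and its failure for non-convex subequations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much regularity does ellipticity alone give to the Harvey--Lawson solution of a fully nonlinear Dirichlet problem with smooth data? This is Nirenberg's problem with no assumption of convexity, symmetry, or uniform ellipticity.

On uniformly convex planar domains we prove a global Hessian estimate whose constant does not depend on the equation. The solution is therefore always $C^{1,1}$, and it is smooth whenever the equation is smooth and strictly elliptic. In higher dimensions we show that even partial regularity fails for smooth strictly elliptic equations. From dimension five on, the singular set can fill all but an arbitrarily small part of the domain. In high dimensions it can be any compact subset, and there is a real-analytic, rotation invariant equation with a solution that is nowhere twice differentiable. These solutions are $C^{1,\alpha}$ for every $\alpha<1$.
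\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{subequation} is a closed, non-empty, proper subset $F\subset\Sym(\RR^n)$ that is preserved by adding positive semi-definite matrices. We study the Dirichlet problem
\begin{equation}\label{eq:BVP}
\begin{aligned}
D^2u\in\partial F&\qquad\text{on }\Omega,\\
u=\varphi&\qquad\text{on }\partial\Omega.
\end{aligned}
\end{equation}
Throughout, $\Omega$ is bounded, smooth and \emph{uniformly convex}: it has a defining function $\rho\in C^\infty(\overline\Omega)$ with $D^2\rho>0$. A continuous function $u$ is a \emph{weak solution} of $D^2u\in\partial F$ if, for every smooth $\phi$, one has $D^2\phi\in F$ at the local maxima of $u-\phi$ and $D^2\phi\notin\operatorname{int}F$ at its local minima.

Harvey--Lawson \cite[\S4, Theorem 6.2]{HL} proved that \eqref{eq:BVP} has exactly one weak solution $u\in C^0(\overline\Omega)$, for every $F$ and every continuous $\varphi$. Nirenberg asked when this solution is smooth (see \cite[Problem 1.4]{PR}). Since existence requires nothing of $F$, it is natural to ask the same question under the bare hypothesis of classical elliptic theory.

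\begin{definition}
A subequation $F$ is \emph{smooth and strictly elliptic} if $\partial F$ is a $C^\infty$ hypersurface whose inward normals are positive definite.
\end{definition}

\begin{problem}\label{prob}
Let $F$ be smooth and strictly elliptic and let $\varphi$ be smooth. Is the weak solution of \eqref{eq:BVP}

\noindent{\rm(i)} smooth on $\overline\Omega$? {\rm(ii)} smooth on an open set of full measure, or at least on a dense open set?
\end{problem}

We prove that the answer to (i) is yes when $n=2$, the only dimension $n\ge2$ without a known counterexample. We also prove that the answer to both parts of (ii) is no.

\subsection{Background: convexity and uniform ellipticity}

The general positive results rest on one of two further hypotheses.

The first is convexity. Building on Caffarelli--Nirenberg--Spruck \cite{CNS} and Trudinger \cite{T95}, Pidaparthy--Rubinstein \cite[Theorem 1.6, Corollary 1.7]{PR} answered (i) affirmatively when $F$ is convex and invariant under a group acting transitively on the sphere. Convex equations without symmetry were treated on strictly convex domains by Krylov \cite{Kr}.

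The second is uniform ellipticity. Under this hypothesis solutions are smooth in the plane, by Nirenberg \cite{Ni}. In every dimension they are twice differentiable almost everywhere, by Trudinger \cite{T89}. Here \emph{twice differentiable} means having a second order Taylor expansion. Savin's theorem \cite{Sa} shows, for any smooth strictly elliptic $F$, that a solution is smooth near each such point. Thus (ii) holds for uniformly elliptic equations. Armstrong--Silvestre--Smart \cite{ASS} further showed that the singular set has dimension less than $n$ if the operator has a uniformly continuous derivative.

Singular solutions do exist. There are uniformly elliptic examples for $n\ge5$ \cite{NTV}. The special Lagrangian equation gives counterexamples to (i) for every $n\ge3$ \cite{NV,WY}; see also \cite{MS24,BOS}. In all of these examples the singular set has measure zero.

\subsection{Results: the plane and higher dimensions}

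\begin{theorem}[Universal estimate in the plane]\label{thm:plane}
For each uniformly convex $\Omega\subset\RR^2$ there is a constant $C=C(\Omega)$ with the following property. For every subequation $F\subset\Sym(\RR^2)$ and every $\varphi\in C^{3,1}(\partial\Omega)$, the weak solution of \eqref{eq:BVP} satisfies
\begin{equation}\label{eq:plane}
\|u\|_{C^{1,1}(\overline\Omega)}\le C\big(\|\varphi\|_{C^{3,1}(\partial\Omega)}+\dist(0,\partial F)\big).
\end{equation}
\end{theorem}

\begin{corollary}[Problem \ref{prob} (i)]\label{cor:plane}
If $n=2$, $F$ is smooth and strictly elliptic, and $\varphi\in C^\infty(\partial\Omega)$, then $u\in C^\infty(\overline\Omega)$.
\end{corollary}

Say that $u$ is \emph{singular exactly on $K$} if it is smooth outside $K$ and is twice differentiable at no point of $K$.

\begin{theorem}[Problem \ref{prob} (ii)]\label{thm:wild}
Let $\Omega\subset\RR^n$ be uniformly convex.
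\begin{enumerate}[label={\rm(\roman*)}]
\item Let $n\ge5$ and $\epsilon>0$. There are a smooth strictly elliptic subequation $F$ and a cubic polynomial $\varphi$ such that the weak solution of \eqref{eq:BVP} is singular exactly on a compact set $K\subset\Omega$ with $|\Omega\setminus K|\le\epsilon$.
\item Let $n\ge100$ and let $K\subset\Omega$ be any compact set. There are a smooth strictly elliptic subequation $F$ and a cubic polynomial $\varphi$ such that the weak solution of \eqref{eq:BVP} is singular exactly on $K$.
\end{enumerate}
In both cases $u\in C^{1,\alpha}(\overline\Omega)$ for every $\alpha<1$.
\end{theorem}

Symmetry and analyticity of the equation do not restore interior regularity. The subequation below satisfies every hypothesis imposed on $F$ in \cite[Corollary 1.7]{PR} except convexity.

\begin{theorem}[Invariant equations]\label{thm:inv}
For all sufficiently large $n$ there is an $O(n)$-invariant, strictly elliptic subequation with real-analytic boundary that has a nowhere twice differentiable weak solution on the unit ball. This solution is $C^{1,\alpha}$ for every $\alpha<1$.
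\end{theorem}

\begin{remark}[In what sense are the results sharp?]\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{thm:plane} and Corollary \ref{cor:plane} are false for every $n\ge3$, by \cite{NV,WY}.
\item Neither norm in \eqref{eq:plane} can be improved, even for convex envelopes \cite{CNS2}. Data in $C^{3,\alpha}$ with $\alpha<1$ do not suffice \cite[Example 11.1]{PR}. The convex envelope of $\cos3\theta$ on the unit disc is not $C^2$: it equals $-1$ on an inscribed triangle and $4x_1^3-3x_1$ on the adjacent cap $\{x_1\ge1/2\}$.
\item One cannot take $\alpha=1$ in Theorems \ref{thm:wild} and \ref{thm:inv}. A $C^{1,1}$ solution is twice differentiable almost everywhere, hence smooth on an open set of full measure \cite{Sa}.
\end{enumerate}
\end{remark}

\begin{remark}[What is not settled here?]
We do not decide Problem \ref{prob} (ii) for $n=3,4$, and the number $100$ is not optimized. The equations in Theorems \ref{thm:wild} and \ref{thm:inv} are built from their solutions, and we do not control the rate at which their ellipticity degenerates at infinity. Theorem \ref{thm:inv} does not assert that the boundary values are smooth.
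\end{remark}

\subsection{New ingredients}

In the plane, the usual barriers for the mixed and normal second derivatives are replaced by a count of signs. Subtract from $u$ its quadratic Taylor polynomial at a boundary point. If either derivative is large, the difference is positive on at most one boundary arc and negative on at most one. This is too few for a solution that vanishes to second order. The count does not involve the ellipticity constants.

The singular solutions come from convex integration. That method usually produces non-uniqueness, whereas \eqref{eq:BVP} has a comparison principle. Two devices reconcile the two.

The first is a \emph{tag}: a block of the Hessian that determines the point $x$, and whose values at distinct points are never comparable. Oscillations in the remaining variables barely affect this block. Ellipticity then constrains the Hessian only at one point at a time (Proposition \ref{prop:realize}).

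The second is a pair of \emph{witness fields}: subspaces that record where the Hessian has become very positive and where it has become very negative. Each new wave is nearly constant along both, so that earlier gains are kept. The witnesses are then tilted slightly to collect the positive and the negative part of the new wave (Lemma \ref{lem:step}). This makes the limiting equation strictly elliptic even when $K$ has interior.

\subsection{Comparison to previous works}

Second derivative bounds for nonlinear equations in two variables go back to Bernstein and Leray \cite{Le}, under structure conditions on the equation. Earlier cases of our planar regularity statements include uniformly elliptic equations \cite{Ni}, convex equations \cite{CNS2,Kr,PR}, and the equation $u_{11}u_{22}=1$ of Mooney--Savin \cite{MS19}. Several of these allow more general domains than we do. Our sign count is a second order analogue of the classical three-point condition for gradient bounds, and the reduction to the boundary in Lemma \ref{lem:max} is classical; see \cite[Chapter 12]{GT}.

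Constructing a function first and fitting an equation to its Hessians afterwards is the strategy of Nadirashvili--Vl\u{a}du\c{t} (see \cite{NTV}). Recently Chu \cite{Chu} found uniformly elliptic equations in $\RR^5$ with singular sets of any prescribed Hausdorff dimension. Those examples concern operators without the differentiability assumed in \cite{ASS}, and the solutions are $C^{1,1}$, hence twice differentiable almost everywhere. As far as we know, no solution of a smooth strictly elliptic equation was known to be singular on a set of positive measure.

Adding small and fast oscillations is Nash's method \cite{Nash}. Freezing their frequencies on the cells of a colored covering is familiar from work such as \cite{DS}. M\"uller--\v{S}ver\'ak \cite{MSv} used convex integration to obtain nowhere $C^1$ weak solutions of elliptic \emph{systems}, for which there is no comparison principle.

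\section{Normalized operators}

This section passes between subequations and operators. We write $|A|$ for the operator norm and identify derivatives of functions on $\Sym(\RR^n)$ with matrices through $\langle A,B\rangle=\tr(AB)$.

Call $\Phi:\Sym(\RR^n)\to\RR$ a \emph{normalized operator} if it is non-decreasing and
\[\Phi(A+tI)=\Phi(A)+t\qquad\text{for all }A,\ t.\]
Such a function is $1$-Lipschitz. Each subequation $F$ is the set $\{\fcal\ge0\}$ for the normalized operator
\begin{equation}\label{eq:canon}
\fcal(A):=\max\{t: A-tI\in F\}.
\end{equation}
Moreover $\partial F=\{\fcal=0\}$ and $|\fcal(0)|\le\dist(0,\partial F)$. If $F$ is smooth and strictly elliptic, then $\fcal$ is smooth and $D\fcal>0$, by the implicit function theorem.

The next lemma produces all the equations in Theorems \ref{thm:wild} and \ref{thm:inv}. Its last step is the patching argument of Greene--Wu \cite{GW}.

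\begin{lemma}\label{lem:sandwich}
Let $\lo\le\up$ be normalized operators, and let $Z=\{\lo=\up\}$. Suppose that for each $A\in Z$ there is a smooth normalized operator $h_A$ with $Dh_A>0$ everywhere and $\lo\le h_A\le\up$ near $A$. Then there is $\fcal\in C^\infty(\Sym(\RR^n))$ with
\[\lo\le\fcal\le\up,\qquad D\fcal>0.\]
In particular, $\{\fcal\ge0\}$ is a smooth strictly elliptic subequation.
\end{lemma}

\begin{proof}
Such an $h_A$ also exists for $A\notin Z$: take $\frac1n\tr$ plus a suitable constant.

\step{1}{A Lipschitz solution.} Choose $A_1,A_2,\dots$ such that the corresponding neighborhoods cover $\Sym(\RR^n)$, and set
\[
\Phi_0:=\tfrac14(\lo+\up)+\tfrac12\sum_{i\ge1}2^{-i}\max\big\{\lo,\min\{h_{A_i},\up\}\big\}.
\]
This is a normalized operator. It lies between $\lo$ and $\up$, strictly so outside $Z$. Every summand is non-decreasing, and near any given point one of them is a positive multiple of some $h_{A_i}$. Hence on each compact set $D\Phi_0\ge cI$ almost everywhere, for some $c>0$.

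\step{2}{Local smoothing.} Fix $A$ and a ball $V\ni A$ with $\lo\le h_A\le\up$ on $\overline V$. Choose $c_V>0$ such that $Dh_A\ge2c_VI$ and $D\Phi_0\ge2c_VI$ near $\overline V$. We claim that $\Phi_0$ is a uniform limit on $V$ of smooth functions $h$ satisfying
\begin{equation}\label{eq:local}
\lo\le h\le\up,\qquad Dh\ge c_VI.
\end{equation}
If $Z=\varnothing$, mollify $\Phi_0$. Otherwise let $d=\dist(\cdot,Z)$, so that $|h_A-\Phi_0|\le\up-\lo\le2d$ on $V$. For each $\delta>0$ there is a smooth $\chi$ with values in $[0,1]$ such that
\[\chi=1\text{ near }Z,\qquad\chi=0\text{ on }\{d\ge\delta\},\qquad d\,|D\chi|\le\delta.\]
Indeed, average a large number of standard cutoffs, the $i$-th of which passes from $1$ to $0$ on $\{4^{-i}\delta\le d\le2\cdot4^{-i}\delta\}$. Let $\Phi_s$ be the mollification of $\Phi_0$ at scale $s$, and put $h=\chi h_A+(1-\chi)\Phi_s$. As $s\to0$,
\[
|h-\Phi_0|\le2\delta+o(1),\qquad Dh\ge(2c_V-2\delta-o(1))I\qquad\text{on }V.
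\]
The compact set $\overline V\cap\supp(1-\chi)$ misses $Z$, so $\lo\le\Phi_s\le\up$ there for small $s$. This proves the claim.

\step{3}{Patching.} Take a locally finite partition of unity $(\eta_i)_{i\ge1}$ with $\supp\eta_i$ contained in such a ball $V_i$. The function $c=\sum\eta_ic_{V_i}$ is continuous and positive. Choose $h_i$ satisfying \eqref{eq:local} on $V_i$ and so close to $\Phi_0$ that $|h_i-\Phi_0||D\eta_i|\le2^{-i-1}c$. Then $\fcal=\sum\eta_ih_i$ lies between $\lo$ and $\up$, and
\[
D\fcal=\sum\eta_iDh_i+\sum(h_i-\Phi_0)D\eta_i\ge\tfrac c2I.\qedhere
\]
\end{proof}

\section{Hessian estimates in the plane}

This section proves Theorem \ref{thm:plane} and Corollary \ref{cor:plane}. We use the following form of Nirenberg's theorem (\cite{Ni}, \cite[\S17.3]{GT}, combined with Schauder theory). If $n=2$, $\fcal$ is smooth and uniformly elliptic, and $\varphi$ is smooth, then $\fcal(D^2u)=0$ has a solution $u\in C^\infty(\overline\Omega)$ with boundary values $\varphi$. For some $\alpha>0$, its $C^{2,\alpha}(\overline\Omega)$ norm is bounded. Both $\alpha$ and the bound depend only on $\Omega$, $\|\varphi\|_{C^3}$, $\|u\|_{C^2}$ and the ellipticity constants of $D\fcal(D^2u)$.

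In the next two subsections $\fcal$ is a smooth, uniformly elliptic, normalized operator, $u$ is this solution, and
\begin{equation}\label{eq:norm}
\fcal(0)=0,\qquad\|\varphi\|_{C^4(\partial\Omega)}\le1.
\end{equation}
The letter $C$ denotes constants that depend only on $\Omega$.

\subsection{Hessian maximum principle}

\begin{lemma}\label{lem:max}
$\max_{\overline\Omega}|D^2u|=\max_{\partial\Omega}|D^2u|$.
\end{lemma}

\begin{proof}
Use any orthonormal coordinates and let $(a^{ij})=D\fcal(D^2u)$. Then $a^{ij}u_{1ij}=0$. Divide by $a^{22}$ and differentiate in $x_1$. The function $h=u_{11}$ satisfies
\[
\partial_1\Big(\frac{a^{11}}{a^{22}}h_1+\frac{2a^{12}}{a^{22}}h_2\Big)+h_{22}=0.
\]
This equation is elliptic and has no zeroth order term, so $|u_{11}|$ attains its maximum on $\partial\Omega$. The direction of the first axis was arbitrary.
\end{proof}

\subsection{Boundary Hessian estimate}

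\begin{proposition}\label{prop:bdry}
$|u|+|Du|+|D^2u|\le C$ on $\partial\Omega$.
\end{proposition}

\begin{proof}
Place a given boundary point at the origin, with inward normal $e_2$.

\step{1}{Gradient and tangential Hessian.} Extend $\varphi$ to $\overline\Omega$ with $C^2$ norm at most $C$. For large $C$, the function $\varphi+C\rho$ is convex and $\varphi-C\rho$ is concave. Since $\fcal(0)=0$, comparison places $u$ between them. Thus $|u(0)|+|Du(0)|\le C$. Differentiating the boundary condition twice gives $|u_{11}(0)|\le C$.

The quadratic Taylor polynomial of $u$ at $0$ can therefore be written as
\[
Q=Q_0+x_2L,\qquad L(x)=u_{12}(0)x_1+\tfrac12u_{22}(0)x_2,
\]
where the coefficients of $Q_0$ are bounded by $C$. Let $R=|DL|$. It remains to bound $R$.

Set $w=u-Q$. Since $\fcal(D^2u)=0=\fcal(D^2Q)$,
\begin{equation}\label{eq:w}
b^{ij}w_{ij}=0,\qquad w=O(|x|^3),
\end{equation}
where $(b^{ij})=\int_0^1D\fcal(D^2Q+sD^2w)\,ds$ is smooth and positive definite on $\overline\Omega$.

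\step{2}{If $R$ is large, then $w$ has at most one zero on $\partial\Omega\setminus\{0\}$.}
The line through $0$ in the direction $(\cos\theta,\sin\theta)$ meets $\partial\Omega$ again at
\[x(\theta)=r(\theta)\sin\theta\,(\cos\theta,\sin\theta).\]
By uniform convexity, $r$ is smooth, positive and $\pi$-periodic, and $r$ and $1/r$ are bounded in $C^4$ by $C$. The function $N(\theta)=(\varphi-Q_0)(x(\theta))$ is $\pi$-periodic and $\|N\|_{C^4}\le C$. It equals $(w+x_2L)(x(\theta))$, so it is $O(|\theta|^3)$ at $\theta=0$. By Taylor's formula with integral remainder, the function
\[\gamma:=\frac{N}{r^2\sin^3\theta}\]
satisfies $|\gamma|+|\gamma'|\le C_1=C_1(\Omega)$. Also $\gamma(\theta+\pi)=-\gamma(\theta)$. For a suitable $\theta_0$,
\begin{equation}\label{eq:trace}
w(x(\theta))=r(\theta)^2\sin^3\theta\;\Gamma(\theta),\qquad\Gamma(\theta):=\gamma(\theta)-R\cos(\theta-\theta_0).
\end{equation}

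Suppose that $R>2C_1$. Modulo $2\pi$, the zeros of $\Gamma$ then lie in the two intervals on which $|\cos(\theta-\theta_0)|<1/2$. On each of these $\Gamma$ is strictly monotone and changes sign. Since $\Gamma(\theta+\pi)=-\Gamma(\theta)$, there is exactly one zero $\theta_*\in[0,\pi)$. We show that this is impossible.

\step{3}{The case $\theta_*=0$.} By \eqref{eq:trace}, $w$ has one strict sign on $\partial\Omega\setminus\{0\}$. The strong maximum principle and Hopf's lemma give $Dw(0)\ne0$, contradicting \eqref{eq:w}.

\step{4}{The case $\theta_*\ne0$.} Now $\{w>0\}\cap\partial\Omega$ is a single arc. By the maximum principle, the closure of each component of $\{w>0\}\cap\Omega$ meets this arc. Since $w>0$ on a connected one-sided neighborhood of the arc, $\{w>0\}\cap\Omega$ is connected. Likewise $\{w<0\}\cap\Omega$ is connected.

Let $p$ be the cubic term of the Taylor expansion of $w$ at $0$. Since $\Gamma(0)\ne0$, \eqref{eq:trace} gives $p(e_1)\neq0$. By \eqref{eq:w}, $b^{ij}(0)p_{ij}=0$. So, up to a linear change of variables, $p$ is a non-zero harmonic cubic. It changes sign across three distinct lines, none of them horizontal. Hence there are four short segments $\sigma_1,\dots,\sigma_4$ in $\Omega$ issuing from $0$, listed in angular order, on which $w$ has alternating signs.

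Say $w>0$ on $\sigma_1$ and $\sigma_3$. Join these by a simple polygonal path in $\{w>0\}\cap\Omega$ that meets them only at its ends. Together with initial pieces of $\sigma_1$ and $\sigma_3$, the path forms a Jordan curve through $0$ on which $w\ge0$. This curve separates $\sigma_2$ from $\sigma_4$, although $\{w<0\}\cap\Omega$ is connected. This contradiction shows that $R\le2C_1$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:plane} and Corollary \ref{cor:plane}}

Under \eqref{eq:norm}, Lemma \ref{lem:max} and Proposition \ref{prop:bdry} give $\|u\|_{C^2(\overline\Omega)}\le C$. To remove \eqref{eq:norm}, replace $u$ by $S^{-1}(u+\frac12\fcal(0)|x|^2)$ and $\fcal(A)$ by $S^{-1}(\fcal(SA)-\fcal(0))$, for a suitable $S>0$. We obtain
\begin{equation}\label{eq:apriori}
\|u\|_{C^2(\overline\Omega)}\le C\big(\|\varphi\|_{C^4}+|\fcal(0)|\big)
\end{equation}
for every smooth, uniformly elliptic, normalized operator.

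Now let $F$ be arbitrary and let $\fcal$ be given by \eqref{eq:canon}. Let $\fcal^s$ and $\varphi^s$ be mollifications at scale $s$. Apply \eqref{eq:apriori} to the operators $(1-s)\fcal^s+\frac s2\tr$ and the data $\varphi^s$. As $s\to0$, a subsequence of the solutions converges in $C^1(\overline\Omega)$ to a function satisfying \eqref{eq:plane}. The operators converge locally uniformly to $\fcal$, so the limit is a weak solution of \eqref{eq:BVP}. Uniqueness proves Theorem \ref{thm:plane}.

In the setting of Corollary \ref{cor:plane}, use instead the operators $(1-s)\fcal+\frac s2\tr$ and the fixed data $\varphi$. By \eqref{eq:apriori}, the Hessians of the solutions stay in a fixed compact set, on which $D\fcal$ is uniformly positive. Nirenberg's estimate and the Schauder estimates then bound all derivatives independently of $s$. Hence $u\in C^\infty(\overline\Omega)$.\qed

\section{From functions to subequations}

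This section gives a criterion for a function to solve some smooth strictly elliptic equation. Split the variables as $x=(z,y)\in\RR^k\times\RR^m=\RR^n$, and write $X_y$ for the $y$-block of a matrix $X$. The $C^1$ norm of a matrix valued function is its supremum plus its Lipschitz constant.

\begin{definition}\label{def:escape}
Let $K\subset\RR^n$ be compact, let $u_0\in C^\infty(\RR^n)$, and let $u_j=u_0+v_1+\dots+v_j$ with $v_i\in C_c^\infty(\RR^n)$. The sequence $(u_j)$ \emph{escapes on $K$} if:
\begin{enumerate}[label=(\alph*)]
\item $\|v_j\|_{C^{1,1-2^{-j}}}+\|D_y^2v_j\|_{C^1}\le2^{-j}$ for all $j\ge1$;
\item each point outside $K$ has a neighborhood on which all but finitely many $v_j$ vanish;
\item for each $x\in K$ there is a sign $\pm$ such that
\[\lmax\big(\pm D^2u_j(x')\big)\longrightarrow\infty\qquad\text{as }(j,x')\to(\infty,x).\]
\end{enumerate}
\end{definition}

By (a) and (b), the limit $u=\lim u_j$ is locally $C^{1,\alpha}$ for all $\alpha<1$ and smooth outside $K$. If $u-\phi$ has a strict local maximum at $x$, with $\phi$ smooth, then uniform convergence gives
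\begin{equation}\label{eq:touch}
x_j\to x\quad\text{with}\quad D^2u_j(x_j)\le D^2\phi(x_j),
\end{equation}
and similarly at minima. A function that is twice differentiable at a point can be strictly touched there from both sides. So by (c), $u$ is singular exactly on $K$.

\subsection{The tag}

\begin{lemma}\label{lem:tag}
If $m(m+1)/2\ge n+1$, there is a homogeneous cubic polynomial $P$ on $\RR^n$ with $\lmax(D_y^2P(x))\ge2|x|$ for all $x$.
\end{lemma}

\begin{proof}
The cubic $H(y)=y_1(y_2^2+\dots+y_m^2)-\frac{m-1}3y_1^3$ is harmonic, and the linear map $y\mapsto D^2H(y)$ is injective. The trace-free matrices in $\Sym(\RR^m)$ form a space of dimension at least $k+m$. So there is a linear map $S$ from $\RR^k$ to this space such that $(z,y)\mapsto S(z)+D^2H(y)$ is injective. A non-zero trace-free matrix has a positive eigenvalue. Take for $P$ a large multiple of $H(y)+\frac12\langle S(z)y,y\rangle$.
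\end{proof}

\subsection{Construction of the equation}

\begin{proposition}\label{prop:realize}
Let $P$ be as in Lemma \ref{lem:tag}, and let $(u_j)$ escape on $K$ with $u_0=P$. Then $u=\lim u_j$ is a weak solution of $D^2u\in\partial F$ on $\RR^n$ for some smooth strictly elliptic subequation $F$.
\end{proposition}

\begin{proof}
By (a), the tags $T_j=D_y^2u_j$ converge uniformly to a continuous map $T$. Since $D_y^2P$ is linear in $x$, (a) also gives
\begin{equation}\label{eq:tag}
\lmax\big(T_j(x)-T_j(x')\big)\ge|x-x'|\qquad\text{for all }x,x'.
\end{equation}
The same inequality holds for $T$. Define
\begin{equation}\label{eq:env}
\begin{aligned}
\lo(X)&:=\limsup_{j\to\infty}\ \max_x\ \lmin\big(X-D^2u_j(x)\big),\\
\up(X)&:=\liminf_{j\to\infty}\ \min_x\ \lmax\big(X-D^2u_j(x)\big).
\end{aligned}
\end{equation}

\step{1}{Basic properties.} By \eqref{eq:tag}, $\lmin(X-D^2u_j(x))\le|X|+1-|x|$. On the other hand, testing at a fixed point outside $K$ bounds the maxima in \eqref{eq:env} from below, uniformly in $j$. So the maxima are attained in a bounded set, and $\lo$ is finite. The same applies to $\up$, and both are normalized operators.

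If $\lo(X)\ge0$, there are therefore $j_i\to\infty$ and $x_i\to x$ such that
\begin{equation}\label{eq:below}
D^2u_{j_i}(x_i)\le X+o(1)I.
\end{equation}
This implies $T(x)\le X_y$, and it implies $D^2u(x)\le X$ if $x\notin K$. Similarly, if $\up(X)\le0$, there are $j_i'\to\infty$ and $x_i'\to x'$ such that
\begin{equation}\label{eq:above}
D^2u_{j_i'}(x_i')\ge X-o(1)I.
\end{equation}

\step{2}{We have $\lo\le\up$, and $\{\lo=\up\}=\Sigma+\RR I$, where $\Sigma=D^2u(\RR^n\setminus K)$.}
Suppose that $\lo(X)\ge0\ge\up(X)$. Step 1 gives $T(x)\le X_y\le T(x')$, so $x=x'$ by \eqref{eq:tag}. Now \eqref{eq:below} and \eqref{eq:above} rule out both signs in (c). Hence $x\notin K$ and $X=D^2u(x)\in\Sigma$. Conversely, every $X\in\Sigma$ satisfies $\lo(X)\ge0\ge\up(X)$ by \eqref{eq:env}.

It follows that $X-tI\in\Sigma$ if and only if $\up(X)\le t\le\lo(X)$. By \eqref{eq:tag}, each line $X+\RR I$ meets $\Sigma$ at most once. Both assertions follow.

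\step{3}{The hypothesis of Lemma \ref{lem:sandwich} holds.} By normalization it suffices to treat $A=D^2u(x_0)$ with $x_0\notin K$. By \eqref{eq:tag}, $\partial_\xi D^2u(x_0)$ has a positive eigenvalue for each $\xi\ne0$. So $D^2u$ is an immersion at $x_0$, and its tangent space $W$ contains no non-zero semi-definite matrix. Separating $W$ from the compact convex set $\{B\ge0,\ \tr B=1\}$ gives a matrix $a>0$ with $\tr a=1$ and $a\perp W$.

Let $\Pi X=X-\langle a,X\rangle I$. This is a projection onto $a^\perp$ that kills $I$ and fixes $W$. Thus $\Pi D^2u$ is an immersion at $x_0$, while $\langle a,D^2u\rangle$ has a critical point there. Hence
\[\langle a,D^2u\rangle=\sigma(\Pi D^2u)\qquad\text{near }x_0,\]
for a smooth function $\sigma$ on $a^\perp$ with $d\sigma(\Pi A)=0$. Cutting off $\sigma-\sigma(\Pi A)$ in a small ball, and shrinking the neighborhood of $x_0$, we can make $\sup|d\sigma|$ as small as we like. Then
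\[h_A(X):=\langle a,X\rangle-\sigma(\Pi X)\]
is a smooth normalized operator with $Dh_A>0$, and $h_A(D^2u)=0$ near $x_0$.

Let $X$ be close to $A$ and put $t=\lo(X)$. Then $|t|\le|X-A|$, since $\lo(A)=0$. Apply \eqref{eq:below} to $X-tI$. The resulting point $x$ satisfies $T(x)\le T(x_0)+2|X-A|I$, so $|x-x_0|\le2|X-A|$ by \eqref{eq:tag}. In particular $x\notin K$ and $D^2u(x)\le X-tI$. Therefore
\[h_A(X)-t=h_A(X-tI)\ge h_A(D^2u(x))=0.\]
This shows that $\lo\le h_A$ near $A$. The proof of $h_A\le\up$ is symmetric.

\step{4}{Conclusion.} Let $\fcal$ be given by Lemma \ref{lem:sandwich} and let $F=\{\fcal\ge0\}$. Suppose that $u-\phi$ has a local maximum at $x$. Adding a quartic to $\phi$, we may assume that it is strict. By \eqref{eq:touch},
\[\fcal(D^2\phi(x))\ge\lo(D^2\phi(x))\ge0.\]
In the same way, $\fcal(D^2\phi)\le\up(D^2\phi)\le0$ at a local minimum.
\end{proof}

\section{Singular sets of large measure}

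This section proves Theorem \ref{thm:wild} (i). Only the plus sign in Definition \ref{def:escape} (c) is needed. Two coordinate directions take turns in carrying a large positive second derivative.

Take $k=2$ and $m=n-2\ge3$, so that Lemma \ref{lem:tag} applies. Let $\xi_j$ be the unit vector along $z_1$ for odd $j$ and along $z_2$ for even $j$. Start from $u_0=P$ and $U_0=\Omega$. We construct open sets $U_j\Subset U_{j-1}$ and functions $v_j\in C_c^\infty(U_{j-1})$ that satisfy (a) and
\begin{equation}\label{eq:five}
|U_{j-1}\setminus U_j|\le2^{-j}\epsilon,\qquad\partial^2_{\xi_j}u_j\ge j\ \text{ on }U_j,\qquad|\partial^2_{\xi_{j-1}}v_j|\le1.
\end{equation}

Given $u_{j-1}$ and $U_{j-1}$, choose an open set $V\Subset U_{j-1}$ with $|U_{j-1}\setminus V|\le2^{-j-1}\epsilon$, and a function $\chi\in C_c^\infty(U_{j-1})$ equal to $1$ on $V$. Choose $\delta\in(0,1)$ with $\delta|V|<2^{-j-1}\epsilon$, and a smooth $1$-periodic function $g$ with $g''=1$ on $(0,1-\delta)$. Let $M=j+\sup_V|D^2u_{j-1}|$. For $\ell>0$ set
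\[
v_j=M\ell^2\chi(x)\,g\big(\langle x,\xi_j\rangle/\ell\big),\qquad
U_j=\big\{x\in V:\langle x,\xi_j\rangle/\ell\in(0,1-\delta)+\ZZ\big\}.
\]
Then $\partial_{\xi_j}^2v_j=M$ on $U_j$. As $\ell\to0$ we have $|V\setminus U_j|\to\delta|V|$, and
\[
\|v_j\|_{C^{1,\alpha}}=O(\ell^{1-\alpha}),\qquad\|D_y^2v_j\|_{C^1}=O(\ell),\qquad\partial^2_{\xi_{j-1}}v_j=O(\ell^2).
\]
So (a) and \eqref{eq:five} hold for small $\ell$.

The set $K=\bigcap_jU_j=\bigcap_j\overline{U_j}$ is compact, $|\Omega\setminus K|\le\epsilon$, and (b) holds. To check (c), let $i\ge j\ge1$ and $x\in U_j$. Let $l\le i$ be the largest index with $x\in U_l$. Near $x$, the function $u_i$ equals either $u_l$ or $u_l+v_{l+1}$. So \eqref{eq:five} gives
\[\lmax(D^2u_i(x))\ge\partial^2_{\xi_l}u_i(x)\ge l-1\ge j-1.\]
Since $U_j$ is a neighborhood of $K$, this proves (c).

Proposition \ref{prop:realize} now supplies $F$. We have $u=P$ on $\partial\Omega$, so by uniqueness $u$ is the weak solution of \eqref{eq:BVP} with $\varphi=P$.\qed

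\section{Prescribed singular sets via witness fields}

This section proves Theorem \ref{thm:wild} (ii). In every ball, a continuous function is touched by a paraboloid from above at some point and from below at some point. So if $K$ has interior, both signs in Definition \ref{def:escape} (c) must occur densely there. We must make the Hessian large at every point of $K$ while keeping all earlier gains of either sign.

Throughout this section
\begin{equation}\label{eq:dims}
q=2p,\qquad n=3q+m,\qquad m\ge0,\qquad p(p+1)/2\ge n+1,
\end{equation}
and $x=(z^+,z^-,z^0,y)\in\RR^q\times\RR^q\times\RR^q\times\RR^m$.

\subsection{Waves that cannot cancel}

\begin{lemma}\label{lem:waves}
There are smooth periodic functions $G_0,\dots,G_n$ on $\RR^q$ and a constant $c_0>0$ such that
\[
\Big|\sum_{c=0}^nt_cD^2G_c(\zeta_c)\Big|\ge c_0\max_ct_c\qquad\text{for all }t_c\ge0,\ \zeta_c\in\RR^q.
\]
\end{lemma}

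\begin{proof}
Let $g(s,t)=\cos s+\cos t+\cos(s+t)$. Its Hessian vanishes only where all three cosines do. This never happens, since $\cos s=\cos t=0$ forces $\cos(s+t)=\pm1$. By periodicity, $|D^2g|$ has a positive lower bound.

Choose distinct vectors $\omega_0,\dots,\omega_n\in\RR^p$ among the $p(p+1)/2$ vectors $e_i+e_j$ with $i\le j$. The matrices $\omega_c\omega_c^T$ are linearly independent. Regard $\zeta\in\RR^q$ as a $2\times p$ matrix and set $G_c(\zeta)=g(\zeta\omega_c)$. Then $D^2G_c(\zeta)=D^2g(\zeta\omega_c)\otimes\omega_c\omega_c^T$. The lemma follows because the linear map $(H_0,\dots,H_n)\mapsto\sum H_c\otimes\omega_c\omega_c^T$ is injective.
\end{proof}

\subsection{The inductive step}

For a pair $a=(a^+,a^-)$ of $q\times q$ matrices, define linear maps $\iota_a^\pm:\RR^q\to\RR^n$ and $\pi_a:\RR^n\to\RR^q$ by
\[
\iota_a^+\zeta=(\zeta,0,a^+\zeta,0),\qquad\iota_a^-\zeta=(0,\zeta,a^-\zeta,0),\qquad\pi_ax=z^0-a^+z^+-a^-z^-.
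\]
They satisfy
\begin{equation}\label{eq:piiota}
\pi_a\iota_b^\pm=b^\pm-a^\pm.
\end{equation}
When $a=a(x)$ is continuous, the images of $\iota_{a(x)}^\pm$ are the witness fields. For smooth $u$, what they record is the pair of continuous functions
\[
\mu^\pm[u,a](x):=\lmax\Big(\pm(\iota^\pm_{a(x)})^TD^2u(x)\,\iota^\pm_{a(x)}\Big).
\]

\begin{lemma}\label{lem:step}
Let $u\in C^\infty(\RR^n)$, and let $a$ be continuous on $\RR^n$ with $|a^\pm|\le1$. Let $K$ be a compact subset of a bounded open set $U$, and let $N>0$ and $\epsilon\in(0,1)$. Then there are $v\in C_c^\infty(U)$ and a continuous $\tilde a$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\|v\|_{C^{1,1-\epsilon}}+\|D_y^2v\|_{C^1}\le\epsilon$ and $|\tilde a^\pm-a^\pm|\le\epsilon$;
\item $\mu^\pm[u+v,\tilde a]\ge\mu^\pm[u,a]-\epsilon$ on $\RR^n$, for both signs;
\item $\max\big\{\mu^+[u+v,\tilde a],\,\mu^-[u+v,\tilde a]\big\}\ge N$ on $K$.
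\end{enumerate}
\end{lemma}

\begin{proof}
We choose, in this order, a tilt $t$, an amplitude $M$, a mesh $\delta$ and a wavelength $\ell$.

\step{1}{The tilt and the amplitude.} Let $C_0=\sum_c\sup|D^2G_c|$, and write
\[A^\pm(x,b)=\pm(\iota_b^\pm)^TD^2u(x)\,\iota_b^\pm.\]
Choose $t>0$ so small that $tC_0\le\epsilon$ and
\begin{equation}\label{eq:t}
|A^\pm(x,b)-A^\pm(x,a(x))|\le\epsilon/2\qquad\text{if }x\in U\text{ and }|b^\pm-a^\pm(x)|\le tC_0.
\end{equation}
Then choose $M$ so large that
\begin{equation}\label{eq:M}
Mt^2c_0^3\ge N+1+|A^\pm(x,a(x))|\qquad\text{for all }x\in K\text{ and both signs.}
\end{equation}

\step{2}{The perturbation.} For $c=0,\dots,n$, give the color $c$ to the open cubes of the grid with vertices $\delta\big(\ZZ^n+\frac c{n+1}(1,\dots,1)\big)$. Cubes of the same color are disjoint. Each of the $n$ coordinates of a point places it on a wall of at most one of the $n+1$ grids, so the cubes cover $\RR^n$.

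Let $Q_h$ be the finitely many cubes that meet $K$, with centers $x_h$ and colors $c(h)$. For small $\delta$ they lie in $U$. Choose $\chi_h\in C_c^\infty(Q_h)$ with $0\le\chi_h\le1$ such that at each point of $K$ some $\chi_h$ equals $1$. Set
\[
v(x)=M\ell^2\sum_h\chi_h(x)\,G_{c(h)}\big(\pi_{a(x_h)}x/\ell\big),\qquad
B(x)=\sum_h\chi_h(x)\,D^2G_{c(h)}\big(\pi_{a(x_h)}x/\ell\big).
\]
At any point at most one term of each color is present. So by Lemma \ref{lem:waves},
\begin{equation}\label{eq:B}
|B|\le C_0\ \text{ on }\RR^n,\qquad|B|\ge c_0\ \text{ on }K.
\end{equation}
Define $E$ by
\begin{equation}\label{eq:D2v}
D^2v(x)=M\pi_{a(x)}^TB(x)\,\pi_{a(x)}+E(x).
\end{equation}
There are two contributions to $E$. Replacing $a(x_h)$ by $a(x)$ costs at most $C(n)MC_0\max_h\operatorname{osc}_{Q_h}a$. This tends to $0$ with $\delta$, independently of $\ell$ and of the cutoffs. The terms in which a derivative falls on $\chi_h$ are $O(\ell)$ once $\delta$ and the cutoffs are fixed. Choosing $\delta$ and then $\ell$ small, we obtain $|E|\le\epsilon/10$.

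The phases do not depend on $y$, so $\|D_y^2v\|_{C^1}=O(\ell)$. Also $\|v\|_{C^{1,1-\epsilon}}=O(\ell^\epsilon)$. Thus the first part of (i) holds for small $\ell$.

\step{3}{The new witnesses.} Write $B=B_+-B_-$ with $B_\pm\ge0$ and $B_+B_-=0$. These matrices depend continuously on $x$ and vanish outside $U$. Set
\[\tilde a^\pm=a^\pm+tB_\pm.\]
The second part of (i) follows from \eqref{eq:B}. By \eqref{eq:piiota}, $\pi_a\iota_{\tilde a}^\pm=tB_\pm$. Moreover $\pm B_\pm BB_\pm=B_\pm^3$ and $|\iota^\pm_{\tilde a}|^2\le5$. So \eqref{eq:t} and \eqref{eq:D2v} give
\[
\pm(\iota_{\tilde a}^\pm)^TD^2(u+v)\,\iota_{\tilde a}^\pm\ \ge\ A^\pm(x,a(x))+Mt^2B_\pm^3-\epsilon I\qquad\text{on }\RR^n.
\]
Since $B_\pm^3\ge0$, this proves (ii). At a point of $K$, one of $|B_+|$ and $|B_-|$ is at least $c_0$, by \eqref{eq:B}. For that sign, \eqref{eq:M} gives (iii).
\end{proof}

\begin{corollary}\label{cor:escape}
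Assume \eqref{eq:dims}. For every smooth $u_0$, every compact $K$ and every open $U\supset K$, there is a sequence $(u_j)$ that starts at $u_0$, escapes on $K$, and has all $v_j$ supported in $U$.
\end{corollary}

\begin{proof}
Start from $a_0=0$. Obtain $(u_j,a_j)$ from $(u_{j-1},a_{j-1})$ by applying Lemma \ref{lem:step} with $\epsilon=2^{-j}$, $N=j$ and the open set $U\cap\{\dist(\cdot,K)<1/j\}$. Then $|a_j^\pm|\le1$ for all $j$, and (a) and (b) hold.

Write $\mu_j^\pm=\mu^\pm[u_j,a_j]$. By (ii), $\mu_i^\pm\ge\mu_j^\pm-1$ for $i\ge j$. Since $|\iota^\pm_{a_i}|^2\le2$,
\begin{equation}\label{eq:keep}
\lmax(\pm D^2u_i)\ge\tfrac12(\mu_j^\pm-1)\qquad\text{on }\{\mu_j^\pm>1\},\text{ for all }i\ge j.
\end{equation}
Fix $x\in K$. By (iii), there is a sign for which $\mu_j^\pm(x)\ge j$ for infinitely many $j$. Each $\mu_j^\pm$ is continuous, so \eqref{eq:keep} gives (c) with that sign.
\end{proof}

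\subsection{Proof of Theorem \ref{thm:wild} (ii)}

Let $p$ be the least positive integer with $p(p+1)/2\ge n+1$, and let $m=n-6p$. Since $n\ge100$, we have $p\ge14$. If $p=14$, then $m\ge16$. If $p\ge15$, then $n\ge p(p-1)/2$ gives $m\ge p(p-13)/2\ge p$. In both cases $m\ge p$, so \eqref{eq:dims} and the hypothesis of Lemma \ref{lem:tag} hold.

Apply Corollary \ref{cor:escape} with $u_0=P$ and $U=\Omega$, and then Proposition \ref{prop:realize}. The limit $u$ is singular exactly on $K$ and equals $P$ on $\partial\Omega$. By uniqueness it is the weak solution of \eqref{eq:BVP} with $\varphi=P$.\qed

\section{Invariant equations}

This section proves Theorem \ref{thm:inv} for $n\ge72+73^2$. An invariant equation sees only eigenvalues, so we store the tag in eigenvalues of high multiplicity.

\step{1}{The function.} Apply Corollary \ref{cor:escape} in $\RR^{72}$, with $p=12$ and $m=0$. This gives a sequence $f_j(z)$ that escapes on the closed unit ball. Put
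\[z_0=-(z_1+\dots+z_{72}),\qquad s_c(z)=20c+z_c\quad(c=0,\dots,72).\]
Then $s_0<s_1<\dots<s_{72}$ for $|z|\le1$, and $\sum_cs_c$ is constant. Divide the remaining $n-72$ variables into groups $y_0,\dots,y_{72}$, each of size at least $73$. On the closed unit ball $\overline B\subset\RR^n$ set
\[u_j=f_j(z)+\tfrac12\sum_cs_c(z)|y_c|^2,\qquad u=\lim u_j.\]
The $z$-block of $D^2u_j$ is $D^2f_j$. So (c) of Definition \ref{def:escape} holds at every point of $\overline B$, with a sign that depends only on $z$. By \eqref{eq:touch}, $u$ is nowhere twice differentiable. It is $C^{1,\alpha}$ for all $\alpha<1$.

\step{2}{The tag.} Number eigenvalues increasingly. The interlacing inequalities state that
\[\lambda_i(X)\le\lambda_i(X_y)\le\lambda_{i+72}(X).\]
So if $\lambda_i(X_y)=\lambda_{i+72}(X_y)$, then $\lambda_{i+72}(X)$ has the same value. Each $s_c(z)$ is an eigenvalue of $D_y^2u_j$ of multiplicity at least $73$. Hence there are fixed indices $i_c$ such that
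\begin{equation}\label{eq:eig}
\lambda_{i_c}(D^2u_j(z,y))=s_c(z)\qquad\text{on }\overline B.
\end{equation}

\step{3}{The envelopes.} Define $\lo$ and $\up$ as in \eqref{eq:env}, with $O^TD^2u_j(x)O$ in place of $D^2u_j(x)$ and with the extrema taken over $x\in\overline B$ and $O\in O(n)$. By \eqref{eq:eig}, $\lo<\infty$ and $\up>-\infty$. The function $u$ is touched from each side by some paraboloid at some interior point, so \eqref{eq:touch} gives $\lo>-\infty$ and $\up<\infty$. Thus both are $O(n)$-invariant normalized operators.

Suppose that $\lo(X)\ge0\ge\up(X)$. Then \eqref{eq:below} and \eqref{eq:above} hold for suitable conjugates of the Hessians, with limit points $(z,y)$ and $(z',y')$. Monotonicity of eigenvalues and \eqref{eq:eig} give
\[s_c(z)\le\lambda_{i_c}(X)\le s_c(z')\qquad\text{for all }c.\]
Since $\sum_cs_c$ is constant, $z=z'$. This rules out both signs in (c) at $z$, a contradiction. By normalization, $\lo<\up$ everywhere.

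\step{4}{The equation.} Apply Lemma \ref{lem:sandwich} to $\frac13(2\lo+\up)$ and $\frac13(\lo+2\up)$, for which $Z=\varnothing$. We obtain a smooth $\fcal$ with
\begin{equation}\label{eq:open}
\lo<\fcal<\up,\qquad D\fcal>0.
\end{equation}
By Whitney's theorem \cite{Wh}, a smooth function on Euclidean space can be approximated by a real-analytic one, together with its gradient, within any positive continuous error. So we may take $\fcal$ real-analytic. Averaging over $O(n)$ preserves both analyticity and \eqref{eq:open}. Finally, $u$ is a weak solution for $F=\{\fcal\ge0\}$, exactly as in Step 4 of Proposition \ref{prop:realize}.\qed

\section{Applications}

\subsection{Planar equations}

Consider the Isaacs equation
\[\inf_\alpha\sup_\beta\big(\langle a_{\alpha\beta},D^2u\rangle-c_{\alpha\beta}\big)=0,\]
where the constant matrices $a_{\alpha\beta}\ge0$ have trace one and $|c_{\alpha\beta}|\le1$. The left side is a normalized operator. By Theorem \ref{thm:plane}, its solutions on a uniformly convex planar domain satisfy $\|u\|_{C^{1,1}}\le C(\Omega)(1+\|\varphi\|_{C^{3,1}})$. This holds even if every $a_{\alpha\beta}$ has rank one.

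Corollary \ref{cor:plane} applies, for instance, to
\[f_1(u_{\xi_1\xi_1})+\dots+f_N(u_{\xi_N\xi_N})=0,\]
where the vectors $\xi_i$ span $\RR^2$ and the $f_i$ are smooth with $f_i(0)=0$ and $f_i'>0$. No convexity or growth condition on the $f_i$ is needed.

\subsection{One equation with arbitrarily large singular balls}

In Theorem \ref{thm:wild} the equation depends on $K$. For balls this dependence can be removed.

\begin{corollary}
For $n\ge100$ there is a smooth strictly elliptic subequation $F$ with the following property. For every $r\in(0,1)$ there is $\varphi\in C^\infty(\partial B_1)$ such that the weak solution of \eqref{eq:BVP} on $B_1$ is singular exactly on $\overline{B_r}$.
\end{corollary}

\begin{proof}
The proof of Theorem \ref{thm:wild} (ii) gives $F$ and a weak solution $u$ on all of $\RR^n$ that is singular exactly on $\overline{B_1}$. The function $r^2u(x/r)$ solves the same equation and is singular exactly on $\overline{B_r}$. Take its restriction to $\partial B_1$ as $\varphi$.
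\end{proof}

\end{document}
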